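# Free Groups of Rational Surface Automorphisms without Invariant Measures

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

If a non-rational projective surface has an automorphism of positive entropy, then its minimal model has a volume form which is preserved by all automorphisms (see [C]). Rational surfaces are not subject to this constraint. Bedford and Kim [BK] showed that their automorphisms of positive entropy occur in families of arbitrarily large dimension. In the cases where they determined the full automorphism group, it acts on the Picard group as an infinite dihedral group. Larger groups appear to be much more rigid: a blowup of the plane at $N$ points has $2N-8$ moduli, and each generator imposes $2N-8$ equations on them.

A group of automorphisms is *non-elementary* if its action on cohomology contains a non-abelian free group. Cantat and Dujardin [CD1,2] developed a rigidity theory for such groups. One of its main themes is *stiffness*, the property that every stationary measure is invariant. They observed that all the examples they had studied preserve some probability measure, and they asked whether there is a non-elementary group on a rational surface which preserves none [CD3, Question 1.11]. We show that there is.

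**Theorem 1.** *For arbitrarily large $N$ there are a blowup $\mathcal X$ of $\mathbf P^2$ at $N$ distinct points and a free group $\Gamma\subset Aut(\mathcal X)$ of rank two such that:*

1. *every nontrivial element of $\Gamma$ has positive entropy;*
2. *every $\Gamma$-orbit is dense in $\mathcal X$ for the Euclidean topology;*
3. *no probability measure on $\mathcal X$ is $\Gamma$-invariant.*

*These surfaces occur in families with at least $(N-1)/2$ moduli, and some of them are defined over number fields.*

In particular, no stationary measure for a generating random walk on $\Gamma$ is invariant. There is also no finite orbit and no invariant curve, so the phenomenon is not produced by blowing up an action which has an invariant measure.

The reason behind Theorem 1 is that any finite set of birational maps can be approximated by automorphisms of a single surface.

**Theorem 2.** *Let $g_1,\dots,g_r$ be birational maps of $\mathbf C^2$. There is a nonempty Zariski open set $\Omega\subset\mathbf C^2$ with the following property. For every compact $K\subset\Omega$ and every $\delta>0$, there are birational maps $f_1,\dots,f_r$, holomorphic near $K$, such that:*

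1. *$|f_j-g_j|<\delta$ on $K$;*
2. *all the $f_j$ lift to automorphisms of one surface $\mathcal X$, which may be taken as in Theorem 1;*
3. *the $f_j$ freely generate a free group whose nontrivial elements have positive entropy.*

*The same holds with $\Omega=\mathbf C^2$ if the $g_j$ are arbitrary holomorphic automorphisms of $\mathbf C^2$.*

Thus behavior which is stable under perturbation can be transplanted to automorphism groups. For instance, such a group can act like a Kleinian group.

**Theorem 3.** *There are a rational surface $\mathcal X$ and a free group $\Gamma\subset Aut(\mathcal X)$ of rank two, whose nontrivial elements have positive entropy, with the following properties. There is a nonempty invariant open set on which $\Gamma$ is a normal family and acts freely and properly discontinuously. There is also an invariant Cantor set which is equivariantly homeomorphic to the boundary of $\Gamma$.*

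Our groups lie in a group generated by three de Jonquières involutions which have different centers and the same base points. We start with three generic involutions, whose base points are unrelated. We then perturb them, raising their degrees, until the three sets of base points coincide. The perturbation is small away from finitely many lines.

The use of involutions follows earlier constructions. Blanc [B] used de Jonquières involutions which fix a common cubic pointwise, so his groups have a curve of fixed points. Lesieutre [L] used Bertini involutions to obtain automorphisms without periodic curves. His surfaces are proposed in [CD3] as candidates for the question above. We do not decide it for them, and our values of $N$ are very large. Theorem 2 is in the spirit of the approximation theorems of Andersén and Lempert [AL] and Kollár and Mangolte [KM]. The idea of realizing a given map as a rescaled return map comes from work on universal dynamics, such as [T]. The last step of the proof of Theorem 1 is the standard covering argument for iterated function systems (see [H]).

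In §1 we describe the involutions. In §2 we construct the configuration which will become their common set of base points, and in §3 we carry out the perturbation. In §4 we show that an invariant set cannot remain close to the exceptional lines. In §5 we choose the initial involutions, and in §6 we prove the three theorems.

## §1. Three involutions with common base points.

Let $\mathcal Y$ be $\mathbf P^2$ blown up at the three coordinate points. The functions
$$y_1=X_2/X_3,\qquad y_2=X_3/X_1,\qquad y_3=X_1/X_2$$
define morphisms $\mathcal Y\to\mathbf P^1$, and they identify $\{X_1X_2X_3\ne0\}$ with the torus $\mathbf T=\{y_1y_2y_3=1\}$. Indices are taken mod 3. An *$i$-line*, or a line of *direction* $i$, is a fiber $\{y_i=a\}$ with $a\in\mathbf C^*$. The complement of $\mathbf T$ is a hexagon. Each of the six fibers $\{y_i=0\}$, $\{y_i=\infty\}$ consists of two adjacent sides, which meet at its *node*.

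When working in direction $i$ we write $(x,y)=(y_{i+1},y_i)$. These coordinates present $\mathcal Y$ as $\mathbf P^1\times\mathbf P^1$ blown up at the *corners* $(\infty,0)$ and $(0,\infty)$.

Let $V$ be the space of quadratic forms $R=Ax^2+2Bx+C$. If $\Delta=B^2-AC\ne0$, then $R$ defines the involution
$$\iota_R(x)=-\frac{Bx+C}{Ax+B}.$$
It exchanges $x$ and $x'$ exactly when
$$Axx'+B(x+x')+C=0.\tag{1.1}$$

Let $\mathcal P_d$ be the space of $V$-valued polynomials $P(x,y)$ of degree at most $d$ in $y$, such that $P(x,0)$ is constant and the coefficient of $y^d$ is a multiple of $x^2$. We set
$$\sigma_P(x,y)=(\iota_{P(\cdot,y)}(x),\,y).$$
This map does not change if $P$ is multiplied by a function of $y$.

We say that $P$ is *simple* if $\Delta(y)$, as a form of degree $2d$, has $2d$ distinct roots. This holds for general $P$, as one sees by taking $B=0$. Over each root, $P(\cdot,y)$ is a nonzero square, and its double root is a *base point*. Two of the base points are the corners. The other $2d-2$ are called *free*.

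**Lemma 1.1.** *If $P$ is simple, then $\sigma_P$ lifts to an automorphism of $\mathcal Y$ blown up at the free base points. It exchanges the two components of each of the $2d$ singular fibers.*

*Proof.* Near a root of $\Delta$ we may assume that $A\neq0$, replacing $x$ by $1/x$ if necessary. We use $u=Ax+B\in\mathbf P^1$ and $\Delta$ as coordinates. Then
$$\sigma_P(u,\Delta)=(\Delta/u,\Delta),\tag{1.2}$$
which is regular after blowing up $u=\Delta=0$ and exchanges the two components of the fiber. ∎

We will need the action along the hexagon. Write $A=yA_1$, $B=yB_1$, $v=1/y_{i+1}$ and $w=1/y_{i+2}$. Then $y=vw$, and
$$\sigma_P(v,w)=\Big(-w\,\frac{A_1+B_1v}{C+B_1w},\ -v\,\frac{C+B_1w}{A_1+B_1v}\Big).\tag{1.3}$$
The two sides in $\{y_i=0\}$ are parametrized by $x=y_{i+1}$ and $z=y_{i+2}$, and they are exchanged according to
$$A_1(0)\,x+B_1(0)+C(0)\,z=0.\tag{1.4}$$
The same formulas hold at $y=\infty$ after inverting all the coordinates. Thus, over any compact set of values of $y$ which carries no free base point, $\sigma_P$ is regular on $\mathcal Y$ and depends continuously on $P$. Near $y=0$ this means dependence on $A_1,B_1,C$.

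A *triple* is $P=(P_1,P_2,P_3)$ with $P_i\in\mathcal P_{d_i}$, and $\sigma_i$ denotes the involution defined by $P_i$ in direction $i$. The triple is *matched* if the $P_i$ are simple and have the same set $\mathcal B\subset\mathbf T$ of free base points. In this case the $d_i$ have a common value $m$, and the $\sigma_i$ are automorphisms of the blowup $\pi:\mathcal X\to\mathcal Y$ of $\mathcal B$. The surface $\mathcal X$ is a blowup of $\mathbf P^2$ at $N=2m+1$ distinct points.

**Proposition 1.2.** *For a matched triple with $m\ge7$, the group $\langle\sigma_1,\sigma_2,\sigma_3\rangle$ is the free product of three groups of order two, and all its elements of infinite order have positive entropy.*

*Proof.* Let $F_i$ be the class of an $i$-line, let $K$ be the canonical class, and set $\kappa=-K^2=2m-8$. The map $\sigma_i^*$ fixes $F_i$ and $K$. The orthogonal complement of these classes is spanned by the differences of the components of the singular fibers, so $\sigma_i^*=-1$ there.

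The classes $e_i=(\kappa F_i-2K)/(2\sqrt\kappa)$ are orthogonal to $K$. They satisfy $e_i^2=1$ and $e_i\cdot e_j=(m-2)/2$ for $i\ne j$, so they are independent, and
$$\sigma_i^*e_i=e_i,\qquad \sigma_i^*e_j=-e_j+(m-2)e_i.$$
Let $\mathcal C_j$ be the set of vectors $\sum v_ke_k$ with $|v_j|\ge2|v_k|$ for $k\ne j$. If $v\in\mathcal C_j$ and $i\ne j$, then the $i$-th coordinate of $\sigma_i^*v$ has modulus at least $(m-3)|v_j|/2\ge2|v_j|$. So $\sigma_i^*$ maps $\mathcal C_j$ into $\mathcal C_i$ and at least doubles the sup norm there. Hence every cyclically reduced word of length at least two has spectral radius greater than one. It has positive entropy by Yomdin's theorem [Y]. ∎

## §2. A configuration of points.

In §§2–4 we fix a *generic* triple $P$. This means that its coefficients are algebraically independent over $\mathbf Q$, that the $d_i$ are odd, and that $d:=\min d_i\ge100$. The free base points of $P_i$ are the *old points* of direction $i$, and the $i$-lines through them are the *old lines*. We will enlarge the set of old points to a set $\mathcal B$ which meets every other line in either zero or four points.

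The construction uses auxiliary parameters, chosen so that they and the coefficients of $P$ are together algebraically independent. They generate a field $\mathbf k_0$.

**Lemma 2.1.** *If the coefficients of $P$ satisfy $r$ independent affine equations over a field $\mathbf k\supset\mathbf k_0$, then $\mathrm{trdeg}(\mathbf k/\mathbf k_0)\ge r$. In particular:*

1. *The coordinates $(x,y)$ of any twelve old points are algebraically independent over $\mathbf k_0$.*
2. *Let $\mathbf k_1$ be the algebraic closure of the field which they generate over $\mathbf k_0$. Take at most 45 distinct lines $\{y_i=a\}$ which are defined over $\mathbf k_1$ and are not old. Then the coefficients of the forms $P_i(\cdot,a)$ are algebraically independent over $\mathbf k_1$.*

*Proof.* If $P$ has $D$ coefficients, then $\mathrm{trdeg}(\mathbf k(P)/\mathbf k)\le D-r$, while $\mathrm{trdeg}(\mathbf k(P)/\mathbf k_0)\ge D$. This gives the first statement.

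The values of $P_i$ on $d-3$ distinct lines can be prescribed independently of each other, and of the coefficients appearing in (1.4). Having a given base point amounts to two linear equations on one such value, and prescribing a value amounts to three affine equations. In each case we adjoin as many numbers as there are equations. ∎

Since $d_i$ is odd, we may divide the old points of direction $i$ into quadruples. For each quadruple $(p_r)_{r\in\mathbf Z/4}$ and each $j\ne i$, we construct a *relay* as follows. Let $k,l$ be the directions other than $j$, and set $x_r=y_j(p_r)$. Choose $\mu$ with $\mu^4=x_1x_2x_3x_4$, choose an auxiliary parameter $\theta_1$, and set $\theta_{r+1}=\theta_rx_r/\mu$. This is consistent mod 4. Define points of $\mathbf T$ by
$$u_r:\ (y_j,y_k)=(\mu,\theta_r),\qquad h_r:\ (y_j,y_k)=(x_r,\theta_r).$$
We call the $h_r$ *holes*. The lines of directions $j,k,l$ through $h_r$ contain $p_r$, $u_r$, $u_{r+1}$, respectively.

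At each hole $h$ we place a *cube*. Choose sets $S_1,S_2,S_3$, each consisting of $1$ and three new auxiliary parameters. The cube consists of the 64 points
$$\big(y_1(h)\lambda_2/\lambda_3,\ y_2(h)\lambda_3/\lambda_1,\ y_3(h)\lambda_1/\lambda_2\big),\qquad\lambda_i\in S_i.$$
Varying $\lambda_i$ moves the point along an $i$-line, so the cube has 48 lines with four points each. The three lines through $h$ are called *outer*, and the other 45 are called *inner*.

Let $\mathcal B$ consist of the old points, the points $u_r$, and the cubes with their holes removed. The lines of the cubes and the lines $\{y_j=\mu\}$ are called *full*. A line is *special* if it is full or old. A *triple point* is a point which lies on three special lines.

**Lemma 2.2.** *Each point of $\mathcal B$ lies on one special line of each direction. A full line contains exactly four points of $\mathcal B$, and an old line contains exactly one. The triple points are the points of $\mathcal B$ and the holes.*

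*Proof.* Three special lines involve at most twelve old points. By Lemma 2.1, any multiplicative relation among their coordinates must therefore hold formally. In particular, the lines we have listed are distinct. An outer line has lost its hole and gained one point $p_r$ or $u_r$, so the first two assertions follow.

Now suppose that three special lines, one of each direction, have coordinates with product 1.

If one of them is inner, it involves a parameter $\lambda$. This can be cancelled only by another line of the same cube with the same $\lambda$, and these two lines meet at a point of the cube.

Suppose that none is inner, but one involves a parameter $\theta_1$. Then the lines are $y_k=\theta_r$, $y_l=1/(\mu\theta_{r'})$ and $y_j=\mu\theta_{r'}/\theta_r$. For $r'=r$ and $r'=r+1$ we obtain $u_r$ and $h_r$. For the other values of $r'$, the last coordinate is $x_rx_{r+1}/\mu$ or $\mu^2/x_{r+3}$, which does not belong to a special line.

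In the remaining case, the coordinate of the $j$-line is a geometric mean of $y_j$ over a set $E_j$, which is a single old point or a quadruple. The product is 1 only if $E_1=E_2=E_3$. A quadruple has relays in only two directions, so this set is a single old point. ∎

Let $D_+=\{|y-1|<1/10\}$.

**Lemma 2.3.** *Let $Z_1,Z_2,Z_3\subset D_+$ be compact, and suppose that $y_j(p)\notin Z_j$ for all old points $p$ and all $j$. Then we may choose the configuration so that no special $j$-line has its coordinate in $Z_j$.*

*Proof.* At most one of the four choices of $\mu$ lies in $D_+$. Take each $\theta_1$ very large. Then take the cube parameters so that they, and their ratios, are all much larger or much smaller than the numbers chosen before. Every special line which involves an auxiliary parameter then has its coordinate near $0$ or $\infty$. ∎

## §3. Matching the base points.

We will perturb $P_i$ so that it acquires four new base points near each full $i$-line. The local model is the involution associated with a curve of bidegree $(2,2)$.

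**Lemma 3.1.** *Let $x_1,\dots,x_4\in\mathbf C$ be distinct, and set $w_j=\prod_{k\ne j}(x_j-x_k)^{-1}$. The map*
$$(s_j)\mapsto R=\sum w_js_j(x-x_j)^2$$
*is an isomorphism from $\{\sum s_j=0\}$ to $V$. If $R$ is nondegenerate and the $s_j$ are distinct, then*
$$H(x,s)=\sum_jw_j(x-x_j)^2\prod_{k\ne j}(s-s_k)$$
*has the form $Rs^2+R's+R''$. Its discriminant has four simple roots, and its base points are $(x_j,s_j)$.*

*Proof.* Any three of the forms $(x-x_j)^2$ are a basis of $V$, and the only relation among the four is $\sum w_j(x-x_j)^2=0$. This gives the isomorphism. It also shows that the coefficient of $s^3$ in $H$ vanishes and that the coefficient of $s^2$ is $R$. So the discriminant has degree four. Finally, $H(x,s_j)$ is a nonzero multiple of $(x-x_j)^2$. ∎

For a full line $L=\{y_i=a_L\}$, we apply Lemma 3.1 to $R_L=P_i(\cdot,a_L)$ and the $x$-coordinates of the four points $p\in\mathcal B\cap L$. We obtain a polynomial $H_L$ and numbers $s_{L,p}$. By Lemma 2.1, the vectors $s_L=(s_{L,p})_p$ for the inner lines of a cube are independent generic vectors of sum zero. Likewise, for any single full line, $s_L$ is generic over the field of definition of the triple points on $L$. In particular, its entries are distinct.

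We regard $s_L$ and the indicator $1_L$ as functions on $\mathcal B$ supported on $L$.

**Lemma 3.2.** *Fix a cube and a point $q$ of it. The functions $1_L$ for the inner lines, together with the functions $s_L$ for the inner lines not through $q$, span the space of functions on the 63 points other than the hole.*

*Proof.* The assertion is Zariski open in the vectors $s_L$, and it is unaffected by adding constants to them. So it suffices to prove it for one choice of these vectors. We will take each $s_L$ that we use to be the indicator of a point of $L$.

Let $W$ be a function on the 63 points which is orthogonal to all the given functions. We identify the cube with $S_1\times S_2\times S_3$, so the hole is $(1,1,1)$. Summing over a coordinate plane through the hole in two ways, we see that $W$ has the same sum along the three outer lines. Thus $W$ extends to the hole so that its sum along all 48 lines is zero. It is then determined by its values on any $3\times3\times3$ subcube.

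If some coordinate of $q$ equals 1, we number the directions so that $q_1=1$. Consider the subcube obtained by omitting $1$ from $S_1$ and $S_2$ and omitting $q_3$ from $S_3$. It meets 27 lines, all of them inner. Identify it with $(\mathbf Z/3)^3$, and assign to each point $b$ the line through $b$ of direction $b_1+b_2+b_3$. This is a bijection from points to lines. Let $s_L$ be the indicator of the point assigned to $L$.

If $q_1=1$, none of these lines contains $q$, and so $W=0$. Otherwise all $q_i\ne1$, and exactly one of these lines contains $q$. Then $W$ vanishes on the subcube except at one point $b$. So $W$ is a multiple of $\bigotimes_i(\delta_{b_i}-\delta_{o_i})$, where $o=(1,1,q_3)$. The 1-line through $o$ is inner, and it misses both $q$ and the subcube. Taking its $s_L$ to be the indicator of $o$, we get $W=0$. ∎

Now we attach parameters $c_L$, $t_L$ and $\mathbf x_L$ to each full line. Their *initial values* are $a_L$, $0$, and the quadruple of $x$-coordinates of $\mathcal B\cap L$. Let $R_Ls^2+R_L's+R_L''$ be the polynomial given by Lemma 3.1 for $\mathbf x_L$ and the fixed form $R_L$. We set
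$$\tilde P_i=P_i+\sum_{L}\frac y{c_L}\left(\frac{t_LR_L'}{y-c_L}+\frac{t_L^2R_L''}{(y-c_L)^2}\right),\tag{3.1}$$
where the sum is over the full $i$-lines.

Each old point $p$ of direction $i$ continues holomorphically to a base point $p^{(i)}$ of $\tilde P_i$, and $p^{(i)}=p$ when $t=0$. Next, the expression $s^2\tilde P_i(x,c_L+t_Ls)$ is holomorphic in $s$ and in all the parameters, and at the initial values it equals $H_L$. So it has four base points $(\tilde x_{L,p},\tilde s_{L,p})$ which depend holomorphically on the parameters. For $p\in\mathcal B\cap L$ we put
$$p^{(i)}=(\tilde x_{L,p},\ c_L+t_L\tilde s_{L,p}).$$

Suppose that there are $\ell_i$ full $i$-lines and that all $t_L\ne0$. Then $\tilde P_i\prod(y-c_L)^2$ belongs to $\mathcal P_{d_i+2\ell_i}$, and we have found $2d_i+4\ell_i$ distinct roots of its discriminant. So it is simple, and its free base points are the points $p^{(i)}$, $p\in\mathcal B$.

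Thus we obtain a matched triple from any solution, with all $t_L\ne0$, of the holomorphic system
$$p^{(1)}=p^{(2)}=p^{(3)}=\tilde p,\qquad p\in\mathcal B,\tag{3.2}$$
where the points $\tilde p\in\mathbf T$ are additional unknowns. The initial values, with $\tilde p=p$, are a solution.

We linearize (3.2) at this solution. The derivative of $(\tilde x_{L,p})_p$ with respect to $\mathbf x_L$ is the identity. Since $t=0$, the variation of $\mathbf x_L$ enters no other linearized equation. So we may eliminate these unknowns, together with the equations for the $x$-coordinates along the full lines. Write
$$v_{p,i}=d\log y_i(\tilde p),\qquad\gamma_L=dc_L/a_L,\qquad\tau_L=dt_L/a_L,$$
so that $v_{p,1}+v_{p,2}+v_{p,3}=0$. The remaining equations are
$$v_{p,i}-\gamma_L-\tau_Ls_{L,p}=0\qquad(L\text{ a full }i\text{-line},\ p\in\mathcal B\cap L),\tag{3.3}$$
$$v_p-\Lambda_p(\tau)=0\qquad(p\text{ old}),\tag{3.4}$$
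where $\Lambda_p$ is linear and depends only on $\tau$.

**Lemma 3.3.** *The equations (3.3), (3.4) are independent. For each triple point $q$, the forms $\tau_L$ for the full lines through $q$ are independent on the space of solutions. If $q$ is a hole, they remain independent when we add the form $\sum_{L\ni q}\gamma_L$.*

*Proof.* We must solve the equations with arbitrary right hand sides, and with prescribed values of the forms in question.

We first solve (3.3). An old point lies on only two full lines, so there we can always solve for $v_p$. At any other point $p\in\mathcal B$ we can solve for $v_p$ if and only if
$$\sum_{L\ni p}(\gamma_L+\tau_Ls_{L,p})\tag{3.5}$$
takes a given value.

Choose $\tau_L$ for the outer lines and the lines $\{y_j=\mu\}$, respecting the prescribed values. In each relay, set $\gamma_L=0$ on $\{y_j=\mu\}$ and on the outer $l$-lines. Choose $\gamma_L$ on the outer $k$-lines so that (3.5) is correct at the points $u_r$. Choose $\gamma_L$ on the outer $j$-lines so that the sums $\sum_{L\ni h_r}\gamma_L$ take any desired values. By Lemma 3.2, we can now use the inner lines to make (3.5) correct at all the remaining points, with prescribed $\tau_L$ on the lines through $q$.

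To satisfy (3.4), note that the construction of §2 can be carried out for any position of the old points. Moving these points and differentiating, we get solutions of the homogeneous equations (3.3) with $\tau=0$, with $\sum_{L\ni h}\gamma_L=0$ at each hole, and with arbitrary $v_p$ at the old points. Adding such a solution corrects (3.4) and changes nothing else that was prescribed. ∎

**Theorem 3.4.** *Let $(v,\gamma,\tau)$ be a general solution of (3.3), (3.4). There is a holomorphic family of matched triples $P^\varepsilon$, $0<|\varepsilon|<\varepsilon_0$, of the form (3.1), with*
$$c_L=a_L(1+\varepsilon\gamma_L)+O(\varepsilon^2),\qquad t_L=\varepsilon a_L\tau_L+O(\varepsilon^2).$$
*As $\varepsilon\to0$, the involution $\sigma_i^\varepsilon$ converges to $\sigma_i$ uniformly on compact subsets of the complement in $\mathcal Y$ of the special $i$-lines.*

*Proof.* By Lemma 3.3 and the implicit function theorem, the solutions of (3.2) form a manifold near the initial values, and a general tangent vector has all $\tau_L\ne0$. We take an arc with this tangent vector. The convergence follows from (3.1) and §1. ∎

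We write $\pi:\mathcal X_\varepsilon\to\mathcal Y$ for the resulting surface, and $G_\varepsilon$ for the group generated by the three involutions.

## §4. Invariant sets.

Suppose that $\varepsilon\to0$ along a sequence, and that $E_\varepsilon\subset\mathcal X_\varepsilon$ are nonempty compact $G_\varepsilon$-invariant sets. Passing to a subsequence, we may assume that $\pi(E_\varepsilon)$ converges to a compact set $E\subset\mathcal Y$ in the Hausdorff metric.

We say that the step $z\mapsto\sigma_i(z)$ is *admissible* if $z$ is not on a special $i$-line. By Theorem 3.4, $E$ is stable under admissible steps. In this section we show that $E$ contains a point from which all short sequences of steps are admissible. The main difficulty is at the triple points, where no step is admissible.

**Lemma 4.1.** *If the tangent vector in Theorem 3.4 is general, then $E$ contains a point which is not a triple point.*

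*Proof.* Let $q$ be a triple point on a full line $L$. Consider the rational function
$$\varphi_{L,q}(s)=\iota_{H_L(\cdot,s)}(x(q)),$$
with values in $L$. It sends $s_{L,p}$ to $p$ for each $p\in\mathcal B\cap L$ other than $q$, so it is not constant. Since $R_L$ is generic, $\varphi_{L,q}(\infty)=\iota_{R_L}(x(q))$ is not a triple point.

If $q\in\mathcal B$, the numerator and denominator of $\varphi_{L,q}$ both vanish at $s_{L,q}$, so $\varphi_{L,q}$ has degree one. The cross ratio of the four numbers $s_{L,p}$ is transcendental over the coordinates of the triple points on $L$. Therefore
$$\varphi_{L,q}(s_{L,q})\text{ is not a triple point.}\tag{4.1}$$

Let $\Sigma_{L,q}\subset\mathbf C$ be the finite set of preimages of triple points under $\varphi_{L,q}$, with $s_{L,q}$ added if $q\in\mathcal B$. These sets do not depend on the tangent vector. By Lemma 3.3, a general tangent vector has the following properties for all choices of $\zeta_L\in\Sigma_{L,q}$. The sums are over the full lines through $q$.

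- If $q$ is a hole, then $\sum(\gamma_L+\tau_L\zeta_L)\ne0$.
- If $q\in\mathcal B$, then $\sum\tau_L(\zeta_L-s_{L,q})=0$ only when every $\zeta_L=s_{L,q}$.

Suppose that $E$ consists of triple points. Choose $z_\varepsilon\in E_\varepsilon$. Along a subsequence, the projection of $z_\varepsilon$ tends to a triple point $q$, and the projections of the three points $\sigma_i^\varepsilon(z_\varepsilon)$ also tend to triple points. We will use only these four limits. So we may move $z_\varepsilon$ slightly and assume that it is a point of $\mathbf T$ which lies on no line through a base point.

Let $L$ be a full $i$-line through $q$. Along a subsequence, $(y_i(z_\varepsilon)-c_L)/t_L$ has a limit $\zeta_L\in\mathbf P^1$. By (3.1), the form which defines $\sigma_i^\varepsilon$ on the line through $z_\varepsilon$ converges projectively to $H_L(\cdot,\zeta_L)$, or to $R_L$ if $\zeta_L=\infty$. So $\sigma_i^\varepsilon(z_\varepsilon)\to\varphi_{L,q}(\zeta_L)$, unless $q\in\mathcal B$ and $\zeta_L=s_{L,q}$. In either case $\zeta_L\in\Sigma_{L,q}$, and
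$$\log\big(y_i(z_\varepsilon)/a_L\big)=\varepsilon(\gamma_L+\tau_L\zeta_L)+o(\varepsilon).$$
If $q$ is a hole, these three quantities have sum zero, which is a contradiction.

So $q\in\mathcal B$. Let $\tilde q$ be the corresponding base point of $P^\varepsilon$, and set $\omega_i=\log(y_i(z_\varepsilon)/y_i(\tilde q))$. Then $\omega\ne0$ and $\sum\omega_i=0$. For each full $i$-line $L$ through $q$,
$$\omega_i=\varepsilon\tau_L(\zeta_L-s_{L,q})+o(\varepsilon).$$
There are at least two such lines, so $\omega=O(\varepsilon)$. We may assume that $\omega/|\omega|$ converges.

If $q$ is old of direction $i$, then $q$ is the only triple point on its $i$-line, so $\sigma_i^\varepsilon(z_\varepsilon)\to q$. By (1.2), this forces $\omega_i=o(|\omega|)$.

Whether or not $q$ is old, we conclude that $\sum\tau_L(\zeta_L-s_{L,q})=0$, and hence that every $\zeta_L=s_{L,q}$. We also conclude that there is a full line $L$ through $q$, say of direction $j$, for which $\omega_j/|\omega|$ has a nonzero limit.

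In the coordinates $x$ and $s=(y-c_L)/t_L$ of this line, we then have
$$\frac{x(z_\varepsilon)-x(\tilde q)}{s(z_\varepsilon)-s(\tilde q)}=O(t_L)\to0.$$
So, after blowing up the base point in these coordinates, $z_\varepsilon$ tends to the point of the exceptional curve given by the direction $\{x=\text{const}\}$. By (1.2), $\sigma_j^\varepsilon(z_\varepsilon)\to\varphi_{L,q}(s_{L,q})$. This contradicts (4.1). ∎

**Lemma 4.2.** *Every point of the hexagon can be moved by at most two admissible steps to a point of $\mathbf T$ which is not a triple point.*

*Proof.* Each side is parametrized by one coordinate $y_j$, and in direction $j$ it is the section $x=0$ or $x=\infty$. Call a point of this side *bad* if its coordinate is $0$, $\infty$, the coordinate of a special $j$-line, or a root of one of the coefficients $A,B,C$ of $P_j$. If the point is not bad, then $\sigma_j$ moves it admissibly to a point of $\mathbf T$ whose $j$-line is not special.

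Now take a bad point. It lies in a fiber $\{y_i=0\}$ or $\{y_i=\infty\}$ of which it is not the node; say the first. The step $\sigma_i$ is admissible and takes it to the adjacent side. If the image were also bad, then (1.4) would hold with $x$ and $z$ algebraic over the field generated by $\mathbf k_0$, the coefficients of $P_{i+1}$ and $P_{i+2}$, and at most eight old points. But the count in Lemma 2.1 shows that the coefficients $A_1(0),B_1(0),C(0)$ of $P_i$ are algebraically independent over this field. ∎

**Lemma 4.3.** *Suppose that $d\ge4^{n+2}$. Every point $z\in\mathbf T$ which is not a triple point can be moved by admissible steps to a point of $\mathbf T$ from which all sequences of at most $n$ steps are admissible.*

*Proof.* We explore the images of $z$ under the reduced words of length at most $2n$, in order of increasing length. They form a tree with root $z$ and three branches. We record *defects* as follows.

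- If $z$ lies on a special $i$-line, we count one defect and omit the $i$-th branch.
- Let $z'$ be a new vertex, reached by $\sigma_i$. Suppose that for some $j\ne i$, the value $y_j(z')$ is $0$, $\infty$, the coordinate of a special $j$-line, or the value of $y_j$ at an earlier vertex. Then we count one defect and do not continue beyond $z'$.

By these rules, the edges which we explore lie on distinct lines, none of them special.

Suppose that three defects occur. Stop at the third, and let $e$ be the number of edges explored. The special lines responsible for defects depend on $b\le12$ old points. Let $\mathbf k$ be generated over $\mathbf k_0$ by the coordinates of these old points and of all the vertices.

The root contributes at most two to the transcendence degree, and each edge contributes at most one. Each defect lowers this count by one. So
$$\mathrm{trdeg}(\mathbf k/\mathbf k_0)\le2b+2+e-3.$$
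On the other hand, the old points and the equations (1.1) for the edges give $2b+e$ independent linear equations on $P$ over $\mathbf k$. This contradicts Lemma 2.1.

Thus there are at most two defects, and one of the three branches has none. Any vertex of depth $n$ in that branch has the required property. ∎

**Proposition 4.4.** *Let $d\ge4^{n+2}$, and let $U\subset\mathcal Y$ be open. Suppose that every point of $\mathbf T$ can be moved into $U$ by at most $n$ steps $\sigma_i$, each regular at the point where it is applied. Then for small $\varepsilon$, every $G_\varepsilon$-orbit in $\mathcal X_\varepsilon$ meets $\pi^{-1}(U)$.*

*Proof.* Otherwise, along a sequence, there are nonempty compact invariant sets $E_\varepsilon$ which miss $\pi^{-1}(U)$. Their limit $E$ misses $U$. By Lemmas 4.1–4.3, $E$ contains a point of $\mathbf T$ from which all sequences of at most $n$ steps are admissible. One of these sequences ends in $U$, which is a contradiction. ∎

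## §5. Prescribing the dynamics.

We now choose the generic triple. On $\mathbf C^2$ we use coordinates $\xi_1,\xi_2$, and we set $\xi_3=-\xi_1-\xi_2$. An *$i$-shear* is a map which preserves $\xi_i$ and has the form
$$\xi_{i+1}\mapsto\alpha(\xi_i)\,\xi_{i+1}+\beta(\xi_i),$$
where $\alpha\not\equiv0$ and $\beta$ are rational. The *singular values* of $\xi_i$ are the zeros and poles of $\alpha$ and the poles of $\beta$. A *chain* is a composition of 1-shears and 2-shears. It is *regular* on a set if, starting from that set, no factor meets a singular value.

For $v\in\mathbf T$ and $t>0$ we define
$$\psi_v(\xi):\qquad y_1=y_1(v)(1+t\xi_1),\qquad y_2=y_2(v)/(1-t\xi_2).$$
This is an affine chart of $\mathbf P^2$, and $y_i=y_i(v)(1+t\xi_i+O(t^2))$ for all three $i$. We will use the words
$$w_j=\sigma_3\sigma_1\sigma_3(\sigma_2\sigma_1)^j\sigma_3,\qquad f_j=w_j^{-1}(\sigma_2\sigma_1)^kw_j.\tag{5.1}$$
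For $j\ne l$, the reduced form of $w_jw_l^{-1}$ begins and ends with $\sigma_3$. So the $f_j$ freely generate a free subgroup of the free product. Let $\mathbf B$ be the open unit ball in $\mathbf C^2$.

**Proposition 5.1.** *For $1\le j\le r$, let $g_j$ be a chain which is regular on a compact set $K_j$, and let $\delta>0$. There are $o\in\mathbf T$, $t>0$, integers $k$ and $n$, compact sets $Z_i\subset D_+$, and generic triples $P$ with $d$ arbitrarily large, such that:*

1. *$\psi_o^{-1}f_j\psi_o$ is within $\delta$ of $g_j$ on $K_j$. Starting from $\psi_o(K_j)$, each letter $\sigma_i$ of $f_j$ is applied at points where $y_i$ is in the interior of $Z_i$.*
2. *No old point $p$ has $y_i(p)\in Z_i$ for any $i$.*
3. *Every point of $\mathbf T$ can be moved into $\psi_o(\mathbf B)$ by at most $n$ regular steps.*

*Proof.* We first construct a triple $Q$ which attracts all points to one point $o$. We then modify it near finitely many lines in order to insert the chains.

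*Step 1: Leaving the hexagon.* For small $\rho>0$ set
$$\mathcal A=\{\rho\le|y|\le4/\rho\},\qquad\mathcal E=\{|y|\le\rho/2\}\cup\{|y|\ge8/\rho\}.$$
On the two parts of $\mathcal E$ we use the models
$$P^0=10y(x^2+x)-1,\qquad P^\infty=10y^{-1}(1+x)-x^2,$$
which correspond to each other under inversion of the coordinates. By (1.3) and (1.4), $P^0$ exchanges the two sides over $0$ by $z=10x+5$. Near the node it acts to first order by $(v,w)\mapsto(10w,v/10)$.

Take three involutions which are close to these models over $\mathcal E$. Consider a point which has no coordinate in $\mathcal A-D_+$, and whose coordinates are not all in $D_+$. We claim that at most two steps, taken over $\mathcal E$, move it to a point with a coordinate in $\mathcal A-D_+$.

If two coordinates are in $D_+$, the third is in $\mathcal A$, so this case does not occur.

If exactly one coordinate is in $D_+$, then one of the others has modulus greater than $4/\rho$. So the third, say $y_i$, has modulus less than $\rho/2$. The step $\sigma_i$ produces a coordinate close to $10D_++5$ or to $(D_+-5)/10$.

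If no coordinate is in $D_+$, the point is near a vertex of the hexagon. Suppose that two coordinates have modulus less than $\rho$; the case of two large coordinates is the same after inversion. If one of the two lies in $\mathcal E$, then the step in its direction produces a coordinate close to $5$ or $-1/2$. If neither does, we take the step in the direction of the third coordinate, which lies in $\mathcal E$. The two small coordinates now have moduli at most $11\rho$ and $\rho/9$, and the previous argument applies.

This proves the claim for small $\rho$, and we fix such a $\rho$.

*Step 2: The triple $Q$.* Over $\mathcal A$ we use the model $P^1=(x+1)^2-10^{-4}$. Let $D_-=\{|y+1|<1/50\}$. The involution of $P^1$ maps the complement of $D_-$ into $\{|x+1|\le1/200\}$. For large $l$, the polynomial
$$P^0+\Big(\frac{4y}{3\rho}\Big)^lP^1+\Big(\frac{4y}{3\rho}\Big)^l\Big(\frac{\rho y}6\Big)^{l+1}P^\infty\ \in\ \mathcal P_{2l+1}$$
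is projectively as close as we wish to the models over $\mathcal E\cup\mathcal A$. Let $Q_1,Q_2,Q_3$ be simple polynomials near it.

If $y_i,y_{i+1}\in D_-$, then $y_{i+2}$ is near 1. So after the step $\sigma_{i+1}$ we have $y_{i+1},y_{i+2}\in D_-$. It follows that $\sigma_1\sigma_3\sigma_2$ maps the bidisk $W=\{y_1,y_2\in D_-\}$ into the concentric bidisk of half the radius. It therefore contracts the Kobayashi metric of $W$ by a fixed factor, and it has a unique fixed point $o$.

We have $|y_3(o)-1|<1/20$. The cycle of $o$ uses one line of each direction, with coordinate in $D_-$. Later we will perturb $Q$ without changing its values on these three lines, so $o$ will not move.

*Step 3: A graph of lines.* Inserting identity maps, we write each $g_j$ as an alternating composition of $2k\ge4$ shears, in which a 1-shear is applied first.

We form a graph with colored edges. It has a tree, rooted at $o$, in which the paths from the root spell the words $w_1,\dots,w_r$, read from the right. At the end of the path $w_j$ we attach a loop of $2k$ edges, with colors alternately 1 and 2. No edge has two trivalent endpoints.

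To each edge $e$ of color $i$ we assign an $i$-line $\{y_i=b_e\}$. The line of the first edge passes through $o$, the three lines at each trivalent vertex are concurrent, and otherwise the lines are general. Then they are distinct, and there are no other triple intersections. Each vertex other than $o$ becomes the intersection point of its lines. We choose the lines so that these points are close to $(1,1/y_3(o),y_3(o))$. All their coordinates then lie in $D_+$.

To each edge $e=(v,v')$ we assign a shear $(\alpha_e,\beta_e)$: the identity on the tree, and the factors of $g_j$ on the $j$-th loop. Let $a=x(v)$, $a'=x(v')$ and $\eta=\eta_e=(y/b_e-1)/t$. We set
$$P_e^t=\frac{a'}a\,\alpha_e(\eta)\,(x-a)^2+\big(x-a'-ta'\beta_e(\eta)\big)^2.$$
By (1.1), its involution sends $a(1+t\xi)$ to $a'\big(1+t(\alpha_e(\eta)\xi+\beta_e(\eta))\big)+O(t^2)$. So, read in the charts $\psi_v$ and $\psi_{v'}$, it converges to the assigned shear as $t\to0$, locally uniformly away from the singular values. On the tree this also holds when an edge is traversed backward.

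Choose a compact set $J_e\subset\mathbf C$, free of singular values, whose interior contains all the values of $\eta$ which occur at $e$ when we follow the sets $K_j$ along the words $f_j$. Choose a rational function $\Theta_e$, with poles at $\infty$ and at all the singular values, such that $|\Theta_e|<1/2$ on $J_e$. Then $J_e^+=\{|\Theta_e|\le2\}$ is also compact and free of singular values.

We make these choices first for the colors 1 and 2. For color 3 there are no singular values, and we take $J_e$ so large that its interior contains $-(J_{e'}^++J_{e''}^+)$ for all edges $e',e''$ of colors 1 and 2. Finally, set
$$Z_i=\bigcup b_e(1+tJ_e),\qquad Z_i^+=\bigcup b_e(1+tJ_e^+),$$
where the unions are over the edges of color $i$. For small $t$ these are disjoint unions inside $D_+$.

*Step 4: Inserting the shears.* We perturb $Q$ so that the following conditions hold.

- No free base point of any $Q_i$ lies on a line of the graph.
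- Let $e$ have color $i$, and let $c$ be the $x$-coordinate of a point where its line meets another line of the graph. Then $Q_i(\cdot,b_e)$, $P_e^0(\cdot,\eta)$ and $(x-c)^2$ are linearly independent whenever $|\Theta_e(\eta)|=1$.

Both conditions are open and dense among the perturbations allowed in Step 2. For the first, a prescribed base point imposes two equations, and the point varies on a curve. For the second, $Q_i(\cdot,b_e)$ must avoid a compact real one-parameter family of complex planes in $V$.

For a large even integer $M$, set
$$P_i=Q_i+y\sum_e\Theta_e(\eta_e)^{-M}P_e^t,$$
where the sum is over the edges of color $i$. After clearing denominators, this belongs to $\mathcal P_{d_i}$, where $d_i=2l+1+M\sum\deg\Theta_e$ is odd.

Fix a small $t$ and let $M\to\infty$. Then $P_i$ converges projectively to $P_e^t$ where $|\Theta_e|<1$, and to $Q_i$ where all $|\Theta_e|>1$, locally uniformly in both cases. This gives (1), and it shows that $P_i$ has no base point over $Z_i$.

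Near $|\Theta_e|=1$, every projective limit of values of $P_i$ is a nonzero combination of $Q_i(\cdot,y)$ and $P_e^t(\cdot,\eta)$. For small $t$, the second condition keeps the double root of such a combination at a fixed distance from all the numbers $c$. The other free base points of $P_i$ converge to those of $Q_i$. This gives (2) for small $t$ and large $M$.

Since $P_i$ does not vanish identically on any fiber, these properties persist under small perturbations in $\mathcal P_{d_i}$. So we may replace $P$ by an arbitrarily close generic triple.

*Step 5: Proof of (3).* For large $M$, the polynomial $P_i$ is close to the models over $\mathcal E\cup(\mathcal A-Z_i^+)$. We first move a given point so that $y_i\in\mathcal A-Z_i^+$ for some $i$. By Step 1, this takes at most two steps unless $y_i\in Z_i^+$ for all three $i$.

In that case, since $t$ is small, the point is within $O(t)$ of a trivalent vertex. By the choice of $J_e$ for color 3, we have $y_3\in Z_3$. So $\sigma_3$ moves the point to within $O(t)$ of the other end of this edge. That vertex is bivalent, and its third line does not belong to the graph. So the image has a coordinate $y_i\in D_+-Z_i^+$.

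Once $y_i\in\mathcal A-Z_i^+$, at most one step gives $y_{i+1}\in D_-$, and at most three more bring the point into $W$. There $\sigma_1\sigma_3\sigma_2$ is a uniform contraction, whose fixed point tends to $o$ as $M\to\infty$. So the number of steps needed to reach $\psi_o(\mathbf B)$ has a bound $n$ which depends on $t$ but not on $M$. ∎

## §6. Proofs of the theorems.

We combine the results of §§3–5 in the following statement.

**Proposition 6.1.** *Let $g_j$ be chains which are regular on compact sets $K_j$, $1\le j\le r$, and let $\delta>0$. There are matched triples, with $m$ arbitrarily large, and an affine chart of $\mathbf P^2$ in which the words $f_j$ of (5.1) are holomorphic near $K_j$ and within $\delta$ of $g_j$ on $K_j$. For these triples, and for all nearby matched triples, the group $G=\langle\sigma_1,\sigma_2,\sigma_3\rangle$ has all its orbits dense and preserves no probability measure.*

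*Proof.* Let $\mathbf B'$ be the closed ball of radius $1/2$. We add to the list of chains the maps $\xi\mapsto\xi/10+c$, where $c$ runs through a finite $1/100$-dense subset of $\mathbf B'$. For these maps we use the closed ball of radius 2 as the compact set.

Apply Proposition 5.1 with $d\ge4^{n+2}$, choose the configuration by Lemma 2.3, and apply Theorem 3.4. No special $i$-line lies over $Z_i$, so the approximation persists for small $\varepsilon$. We identify $\mathbf B$ with an open subset of $\mathcal X=\mathcal X_\varepsilon$ by means of $\psi_o$. If the approximation is close enough, we have:

- The elements $f_c\in G$ corresponding to the added maps are strict contractions of $\overline{\mathbf B}$ into $\mathbf B$. The interiors of the sets $f_c(\mathbf B')$ cover $\mathbf B'$, and two of the sets $f_c(\overline{\mathbf B})$ are disjoint.
- By Proposition 4.4, finitely many translates of $\mathbf B$ cover $\mathcal X$.

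Both properties persist for nearby matched triples.

If $\nu$ is a finite invariant measure, the first property gives $\nu(\mathbf B)\ge2\nu(\mathbf B)$. So $\nu(\mathbf B)=0$, and the second property gives $\nu=0$.

For every $l$, each point of $\mathbf B'$ lies in some set $f_{c_1}\cdots f_{c_l}(\mathbf B)$, and the diameters of these sets tend to zero. Since every orbit meets $\mathbf B$, every orbit closure contains $\mathbf B'$. In particular, every orbit meets the interior of $\mathbf B'$, so the translates of $\mathbf B'$ cover $\mathcal X$. Hence every orbit closure is $\mathcal X$. ∎

*Proof of Theorem 1.* Take a triple from Proposition 6.1, and let $\Gamma=\langle\sigma_1\sigma_2,\sigma_2\sigma_3\rangle$. By Proposition 1.2, this is a free group of rank two and of index two in $G$, and it satisfies (1).

If $\nu$ were a $\Gamma$-invariant probability measure, then $\nu+\sigma_{1*}\nu$ would be $G$-invariant. This proves (3). If $E$ is a minimal closed $\Gamma$-invariant set, then so is $\sigma_1E$, and $E\cup\sigma_1E=\mathcal X$. The two sets are equal or disjoint, and $\mathcal X$ is connected. So $E=\mathcal X$, which proves (2).

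We now count parameters. We have $\dim\mathcal P_m=3m-1$. In $\mathbf P(\mathcal P_m)^3$, the matched triples are locally defined by $4(2m-2)$ equations. So they form a set of local dimension at least
$$3(3m-2)-4(2m-2)=m+2.$$
A matched triple is determined by $\mathcal B$. Indeed, $\mathcal B$ determines the action of $\sigma_i$ on the Picard group, and an automorphism which acts trivially there is a linear map fixing all $N$ points. Dividing by the torus, we get a family of dimension at least $m=(N-1)/2$ of point sets modulo projective equivalence. A surface has only countably many presentations as a blowup of $\mathbf P^2$, so this is also a lower bound for the number of moduli.

Finally, the set of matched triples is constructible over $\mathbf Q$, so its algebraic points are dense in the Euclidean topology. ∎

*Proof of Theorem 2.* The chains form a group which contains all affine maps and the map $(\xi_1\xi_2,\xi_2)$. It therefore contains all monomial birational maps. The map $(1/\xi_1,\xi_2/\xi_1)$ and the affine maps generate $PGL_3(\mathbf C)$. By the Noether–Castelnuovo theorem, $PGL_3(\mathbf C)$ and $(1/\xi_1,1/\xi_2)$ generate all birational maps of the plane.

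So each $g_j$ is a chain. We take $\Omega$ to be a Zariski open set on which all these chains are regular, and we apply Proposition 6.1. Assertion (3) follows from (5.1) and Proposition 1.2.

By [AL], every holomorphic automorphism of $\mathbf C^2$ is a locally uniform limit of compositions of linear maps and maps $(\xi_1,e^{a(\xi_1)}\xi_2+b(\xi_1))$ with $a,b$ entire. Replacing $e^a$ and $b$ by Taylor polynomials, we obtain approximating chains which are regular on $K$. This proves the last statement. ∎

*Proof of Theorem 3.* Choose five disks $D_0,D_{\pm1},D_{\pm2}\subset\mathbf C$ with disjoint closures. For $j=1,2$, let $m_j$ be a Möbius map which takes the exterior of $D_{-j}$ onto $D_j$, and set $m_{-j}=m_j^{-1}$. Let
$$g_j(\xi)=(m_j(\xi_1),m_j(\xi_2)),\qquad U_j=D_j\times D_j.$$
Then
$$g_j(\overline{U_l})\subset U_j\qquad\text{for }j\ne0,\ l\ne-j.\tag{6.1}$$

The monomial map $(1/\xi_1,\xi_2)$ is a chain which is regular where $\xi_1\xi_2\ne0$. Conjugating by a translation, we can write it as a chain which is regular where $\xi_1(\xi_2-c)\ne0$, with $c$ as large as we like. So $g_j$ can be written as a chain which is regular on any given compact set that avoids its poles. By Proposition 6.1, there are automorphisms $f_1,f_2$ such that $f_1,f_2$ and their inverses satisfy (6.1). They generate a free group $\Gamma$ whose nontrivial elements have positive entropy.

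Every nontrivial reduced word maps $U_0$ into the bidisk of its leftmost letter. So $\Gamma$ is a normal family on $U_0$, and the translates of $U_0$ are pairwise disjoint. Their union is the required open set.

By (6.1), the generators uniformly contract the Kobayashi metrics of the bidisks. So for each infinite reduced word $j_1j_2\cdots$, the nested sets $f_{j_1}\cdots f_{j_{l-1}}(\overline{U_{j_l}})$ shrink to a point. This defines a continuous, injective, equivariant map from the boundary of $\Gamma$ to $\mathcal X$. Its image is the required Cantor set. ∎
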